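\documentclass[a4paper,11pt]{article}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{mydef}[lemma]{Definition}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cT}{\mathcal T}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}

\title{\sffamily\bfseries Chowla's non-vanishing conjecture over $\FF_q(T)$\\ with exponent $7/8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $q$ be an odd prime power. We show that the proportion of squarefree $D\in\FF_q[T]$ of degree $n$ with $L(\frac12,\chi_D)=0$ is $O_\epsilon(n^{-7/8+\epsilon})$, uniformly in $q$. The best explicit exponent known before was $1/2000$. At every other point of the critical line we obtain the exponent $1/2$.
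\end{abstract}

\section{Introduction}
A conjecture of Chowla \cite{Cho} predicts that quadratic Dirichlet $L$-functions do not vanish at the central point. Over $\Q$ this is known for a positive proportion of characters by work of Soundararajan \cite{Sou}. Over $\FF_q(T)$ there are infinitely many counterexamples, found by Li \cite{Li}, and the problem is to decide how rare they are.

For an odd prime power $q$ and a point $s$ with $\mathrm{Re}(s)=\frac12$, put
\[
N_q(s;n):=\#\{D\in\FF_q[T]:\ \deg D=n,\ D\text{ squarefree},\ L(s,\chi_D)=0\},
\]
where $\chi_D=\left(\frac D\cdot\right)$. The trivial bound is $q^{n+1}$. Koymans, Pagano and Shusterman \cite[Theorem 1.1]{KPS} proved that $N_q(\frac12;n)\ll q^{n+1}n^{-c}$ for a small unspecified $c>0$, provided that $q\equiv1\bmod8$ and $n$ is odd. Shen \cite{Shen} removed both conditions and obtained $N_q(\frac12;n)\ll_q q^{n+1}n^{-1/2000}$. Our main result is the following.

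\begin{theorem}\label{tMain}
For every $\epsilon>0$ there is $C>0$ such that, for all odd prime powers $q$ and all $n\geq1$,
\[
N_q(\tfrac12;n)\leq \frac{Cq^{n+1}}{n^{7/8-\epsilon}}.
\]
More generally, for $h\geq2$ the number of squarefree $D$ of degree $n$ with a central zero of order at least $h$ is $O_{h,\epsilon}\big(q^{n+1}n^{-1+2^{-h(h+1)/2}+\epsilon}\big)$.
\end{theorem}

Central zeros have even order, so the first statement is the case $h=2$ of the second. The argument applies on the whole critical line, where only algebraic values of $q^{-s}$ are relevant.

\begin{theorem}\label{tLine}
Let $q$ be an odd prime power, let $\mathrm{Re}(s)=\frac12$ and suppose that $q^{-s}$ is algebraic. Then $N_q(s;n)\ll q^{n+1}n^{-1/2+\epsilon}$, with an implied constant depending only on $\epsilon>0$ and the degree of $q^{-s}$.
\end{theorem}

This is a quantitative form of \cite[Conjecture 1]{KPS}.

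\begin{corollary}
For fixed odd $q$ and fixed $s$ on the critical line, $N_q(s;n)=o(q^{n+1})$ as $n\to\infty$.
\end{corollary}

\subsection{Comparison with the literature}
Bui and Florea \cite{BF} obtained central non-vanishing for more than $94\%$ of the family from the one-level density. Ellenberg, Li and Shusterman \cite{ELS} used odd torsion in Jacobians to bound the limiting proportion of vanishing by a quantity that tends to zero with $q$.

The density one theorems of \cite{KPS} and \cite{Shen} rest on Smith's $2$-adic method \cite{Smi}. A zero produces cocycles that lift modulo every power of $2$, and a pairing obstructs each successive lift half of the time. In \cite{KPS} this is a diagonal pairing, treated with quartic spin symbols. Shen observed that a central zero produces two independent cocycles, so that an off-diagonal pairing suffices. Shen's theorem holds over every global function field of odd characteristic, whereas we only consider $\FF_q(T)$.

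We use several ideas from these papers. The $2$-adic reformulation and the use of three primes to reach the diagonal come from \cite{KPS}. From \cite{Shen} we take the pair of cocycles, their extension to a free group, and the iteration for a fixed reduction modulo $2$. Repeated Cauchy--Schwarz entered the subject through \cite{KS} and \cite{KPS}. The description of Frobenius as a braid, with longitudes and Fox calculus, is due to Ihara \cite{Ih1,Ih2} and was developed in \cite{KMT}; see \cite{Mor} for the underlying analogy between primes and links.

\subsection{Method of proof}
Let $D$ have $r$ prime factors. We attach to $D$ a $2$-adic matrix $M(D)$ of size $r+1$ that detects the zero. A central zero forces a symmetric $2\times2$ block to vanish, which should cost a factor $8$ for each binary digit. Each prime factor of $D$ gives access to one digit. Heuristically, the best bound available along these lines is therefore
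\[
\sum_{r\geq0}\frac{(\log n)^r}{n\cdot r!}\,8^{-r}=n^{-7/8}.
\]
To reach it we have to use all three entries of the block and essentially all prime factors, whatever their size and whatever the ramification of the cocycles there.

We do this without governing fields or spin symbols. We choose generators of the geometric fundamental group \emph{at random}, subject to their product generating inertia at infinity. This product relation gives one identity \eqref{eW} in a free group, from which every reciprocity law that we need follows by Fox calculus. In particular, the part of $M(D)$ that is linear in a prime $\pi$ depends only on the longitude of $\pi$, as for link homotopy invariants \cite{Mil,HL}. The random choice makes this longitude equidistributed. A single round of Cauchy--Schwarz then shows that the distribution of a truncation of $M(D)$ is nearly invariant under explicit translations, and the rest is linear algebra.

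One expects a saving that is exponential in $n$. We do not prove this, and the computation above suggests that it needs a different method.

\subsection{Layout of the paper}
Section \ref{sPre} constructs $M(D)$ and proves equidistribution of longitudes. Section \ref{sRec} contains the reciprocity law. Section \ref{sGrid} deals with factorization patterns and the first digit. The reflection principle is proved in Section \ref{sRef}, and the main theorems in Section \ref{sCS}.

\section{Preliminaries}\label{sPre}
\subsection{Notation}
The function $L(s,\chi_D)$ is a polynomial in $u=q^{-s}$, and scaling $D$ by a constant replaces $u$ by $\pm u$. It thus suffices to count \emph{monic} squarefree $D$ for which a given $\alpha$ with $|\alpha|=q^{-1/2}$ is a zero. We may assume that some such $D$ exists, so $\alpha^{-1}$ is a Weil $q$-number. We use the following conventions.
\begin{itemize}
\item The complex conjugate of $\alpha$ is $\alpha^*:=1/(q\alpha)$. In the \emph{central case} $\alpha=\alpha^*$ we fix $h\geq2$. Otherwise we put $h:=1$. In both cases $\nu:=h(h+1)/2$, and $D$ is \emph{exceptional} if $\alpha$ is a zero of order at least $h$.
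\item We put $R:=\Z[\alpha^{-1}]\otimes\Z_2$. It contains $\alpha$ as a unit and carries the involution $*$. Let $k$ be the order of $\alpha$ modulo the Jacobson radical of $R$, which is odd.
\item $K$ is a completion of $\Q(\alpha)$ above $2$, with integers $\OO$ and uniformizer $\varpi$. Matrices over $R$ act on vectors over $K$ through $R\to\OO$. If $\alpha\equiv\alpha^*\bmod2\OO$, then $\alpha\equiv1\bmod\varpi$.
\item A \emph{prime} is a monic irreducible polynomial of degree at most $n$. We order the primes once and for all by non-decreasing degree, and identify $D$ with its set of prime factors.
\item We write $[g,g']=gg'g^{-1}g'^{-1}$. Characters and cocycles are extended linearly to group rings.
\item Constants depend only on $\epsilon$, $h$ and $[\Q(\alpha):\Q]$, and $n$ is large in terms of these.
\end{itemize}
Both theorems follow once we show that $O(q^nn^{-1+2^{-\nu}+\epsilon})$ polynomials $D$ are exceptional.

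\subsection{Frames}
For a set $S$ of primes, let $Z_S\subset\overline{\FF}_q$ be the set of their roots, and let $\Pi_S$ be the maximal pro-$2$ quotient of $\pi_1(\mathbb A^1_{\overline{\FF}_q}-Z_S)$. We drop the subscript when $S$ consists of all primes. By \cite[XIII, 2.12]{SGA}, the group $\Pi$ is free pro-$2$ on elements $x_\theta$, $\theta\in Z$, such that $x_\theta$ generates an inertia group above $\theta$ and the product $y_0$ of the $x_\theta$, in some order, generates an inertia group above $\infty$. The moves
\begin{equation}\label{eHur}
(x,x')\mapsto(xx'x^{-1},x),\qquad (x,x')\mapsto(x',x'^{-1}xx')
\end{equation}
on adjacent generators show that any order can be achieved with the same $y_0$.

Fix $y_0$, and fix a geometric Frobenius $\Phi$ in the corresponding decomposition group that acts trivially on $\sqrt T$. Then $\Phi$ fixes $\sqrt D$ for all monic $D$. The automorphism $\varphi(g):=\Phi^{-1}g\Phi$ acts on every $\Pi_S$, and $\varphi(y_0)=y_0^q$.

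Now mark one root of each prime. Order $Z$ by listing first the marked roots, in the order of their primes, and then the others, according to some fixed order on $Z$. A \emph{frame} is a marking together with a basis $(x_\theta)$ of inertia generators whose ordered product is $y_0$. Passing to the abelianization shows that the conjugacy class of $x_\theta$ does not depend on the frame. Hence the frames with a given marking form a torsor under the compact group $\mathcal A$ of automorphisms of $\Pi$ that fix $y_0$ and each of these classes.

\emph{From now on the marking is uniformly random, and given the marking the frame is Haar-random.} The \emph{$S$-data} consist of $S$, its marked roots and the images in $\Pi_S$ of the $x_\theta$ with $\theta\in Z_S$.

The element $\varphi(x_\theta)$ generates an inertia group above $\theta^q$. Using the abelianization again, we get
\[
\varphi(x_\theta)=g_\theta x_{\theta^q}^qg_\theta^{-1}
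\]
for some $g_\theta\in\Pi$. A basis element of a free pro-$2$ group generates its own centralizer, so $g_\theta$ is unique if we require its exponent sum in $x_{\theta^q}$ to be $0$. For $\theta\in Z_S$, the image of $g_\theta$ in $\Pi_S$ is then determined by the $S$-data.

\subsection{Longitudes}
The \emph{free group} on $a_0$ and finitely many further letters will mean the following completion of the discrete free group: we use the normal subgroups that have $2$-power index in the kernel of the exponent sum of $a_0$ modulo $k$. The normal closure of the further letters is a pro-$2$ group. In the central case $k=1$, and this is just the free pro-$2$ group. Cocycles with values in pro-$2$ modules can be prescribed freely on the letters $a_j$. Equivalently, the $a_j-1$ form a left, and also a right, basis of the augmentation ideal of the completed group ring over $\Z_2$. This gives the Fox derivatives $\partial/\partial a_j$, cf.\ \cite{Ih2}.

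Let $S=\{\pi_1<\dots<\pi_r\}$ and $d_i:=\deg\pi_i$. In the free group on $a_0$ and the $x_\theta$ with $\theta\in Z_S$, put $b_\theta:=a_0\varphi(x_\theta)a_0^{-1}$. Let $\cF_S$ be the quotient by the relations $b_\theta=x_\theta$ for \emph{unmarked} $\theta$. It receives a map from $\Pi_S$. If $\theta$ is the marked root of $\pi_i$, put $a_i:=x_\theta$ and $b_i:=b_\theta$, and define the \emph{longitude} of $\pi_i$ by
\[
y_i:=a_0g_\theta\cdot a_0g_{\theta^q}\cdots a_0g_{\theta^{q^{d_i-1}}}.
\]

\begin{lemma}\label{lFree}
The group $\cF_S$ is free on $a_0,\dots,a_r$. We have $b_i=y_ia_i^{q^{d_i}}y_i^{-1}$ for $i\geq1$, and
\begin{equation}\label{eW}
W:=b_1\cdots b_r\,(a_1\cdots a_r)^{-1}\,y_0a_0y_0^{-q}a_0^{-1}=1.
\end{equation}
Killing $a_l$ gives a map $\cF_S\to\cF_{S-\{\pi_l\}}$ that is compatible with $\Pi_S\to\Pi_{S-\{\pi_l\}}$ and with all $y_i$ for $i\neq l$.
\end{lemma}

\begin{proof}
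Modulo the Frattini subgroup of the normal closure of the $x_\theta$ we have $b_\theta\equiv a_0x_{\theta^q}a_0^{-1}$. So $a_0,\dots,a_r$ and the relators $x_\theta b_\theta^{-1}$, for unmarked $\theta$, generate the original free group. They are as many as its letters, hence form a basis. The formula for $b_i$ follows by substituting the relations along the orbit of $\theta$. If $w$ is the product of the unmarked $x_\theta$, then $a_1\cdots a_rw=y_0$ and $b_1\cdots b_rw=a_0y_0^qa_0^{-1}$, which gives \eqref{eW}. Finally, killing the $x_\theta$ above $\pi_l$ sends each relator to a relator or to $1$.
\end{proof}

\begin{lemma}\label{lCheb}
Suppose that $S$ contains no prime of degree $d\leq n$. Let $\pi$ be a uniformly random prime of degree $d$, independent of the frame, and let $y$ be the image of its longitude in $\cF_S$. Condition on the $S$-data. Then for all $c\in\Pi_S$, and all $f\colon\cF_S\to\mathbb C$ with $|f|\leq1$ that factor through a finite quotient $\Gamma$, we have
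\[
\EE f(yc)-\EE f(y)\ll|\Gamma|^{1/2}\,|Z_S|\,q^{-d/2}.
\]
\end{lemma}

\begin{proof}
Let $\theta$ be the marked root of $\pi$. One can change it by moves \eqref{eHur} that each involve a root of $\pi$. These commute with $\mathcal A$ and preserve the $S$-data. Hence, given the $S$-data, $\theta$ is uniform among the elements of degree $d$ over $\FF_q$.

Let $g_j\in\Pi_S$ be the image of $g_{\theta^{q^j}}$, and put $F:=\Phi g_0\cdots\Phi g_{d-1}$. The same product formed with $\Pi$ conjugates $x_\theta^{q^d}$ to $x_\theta$, as does a geometric Frobenius in the decomposition group of $x_\theta$. The two differ by a power of $x_\theta$. So $F$ is a geometric Frobenius element of the point $\theta\in(\mathbb A^1-Z_S)(\FF_{q^d})$.

Let $\mathcal A_S\subseteq\mathcal A$ be the subgroup acting trivially on $\Pi_S$. An element of $\mathcal A_S$ conjugates $x_{\theta^{q^j}}$ by an element with a well-defined image $z_j\in\Pi_S$. This gives a continuous anti-homomorphism $\mathcal A_S\to\Pi_S^d$, which is onto. Indeed, given $j$ and $\eta\in Z_S$, let $x,x'$ be $x_{\theta^{q^j}}$ and $x_\eta$ in increasing order. Artin's automorphism \cite{Art}, which conjugates $x$ and $x'$ by $xx'$ and the generators between them by $[x,x']$, lies in $\mathcal A_S$. It has $z_j=x_\eta$ and all other coordinates trivial.

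Applying a Haar-random element of $\mathcal A_S$ preserves the law of the frame and the $S$-data. It replaces $g_j$ by $\varphi(z_j)g_jz_{j+1}^{-1}$ and $F$ by $z_0Fz_0^{-1}$, where $z_0=z_d,z_1,\dots,z_{d-1}$ are independent and Haar-random. Consequently $(g_0,\dots,g_{d-2})$ is independent of $F$, and $F$ is a random $\Pi_S$-conjugate of the Frobenius of $\theta$.

Let $\Gamma_0$ be the image of $\Pi_S$ in $\Gamma$, and let $\Psi$ be a non-trivial irreducible unitary representation of $\Gamma_0$. By Schur's lemma, the average of $\Psi(\Phi^{-d}F)$ over the conjugates of $F$ vanishes unless $\Psi\circ\varphi^d\cong\Psi$ as representations of $\Pi_S$. In that case $\Psi$ extends to a representation of $\Pi_S\rtimes\overline{\langle\Phi^d\rangle}$ with finite image, and the average is $\Psi(\Phi^{-d})\operatorname{tr}\Psi(F)/\dim\Psi$. The extension is tame, geometrically irreducible and geometrically non-trivial. So Weil's bound \cite{Weil} shows that its Frobenius traces, summed over $\FF_{q^d}-Z_S$, have absolute value at most $|Z_S|q^{d/2}\dim\Psi$. Only $O(q^{d/2})$ points have degree below $d$, so $\EE\,\Psi(\Phi^{-d}F)$ has operator norm $O(|Z_S|q^{-d/2})$.

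By Plancherel, the law of $\Phi^{-d}F$ in $\Gamma_0$ is within $O(|\Gamma|^{1/2}|Z_S|q^{-d/2})$ of uniform in total variation. Given $g_0,\dots,g_{d-2}$, the element $g_{d-1}$ is a fixed left translate of $\Phi^{-d}F$, and $y$ is a fixed left translate of $g_{d-1}$. The lemma follows.
\end{proof}

\subsection{Reinterpretation of vanishing}
Let $D=\pi_1\cdots\pi_r$. Define characters $\rho,\rho^*,\kappa$ of $\cF_D$ by
\[
\rho(a_0)=\alpha,\qquad\rho^*(a_0)=\alpha^*,\qquad\rho(a_i)=\rho^*(a_i)=-1\ \ (i\geq1),\qquad\kappa=\rho\rho^*.
\]
For $v=(v_0,\dots,v_r)$, let $\psi_v$ be the cocycle with $\psi_v(a_j)=v_j$ and $\psi_v(gg')=\psi_v(g)+\rho(g)\psi_v(g')$. Note that
\begin{equation}\label{eComm}
\psi_v([g,g'])=(1-\rho(g'))\psi_v(g)-(1-\rho(g))\psi_v(g').
\end{equation}
Define a matrix $M=M(D)$ over $R$ and signs $\sigma=\sigma(D)\in\{\pm1\}^r$ by
\[
(Mv)_i=\psi_v(y_i)\quad(0\leq i\leq r),\qquad\rho(y_i)=\sigma_i\alpha^{d_i}\quad(1\leq i\leq r).
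\]
We call $v\in K^{r+1}$ \emph{null} if $\psi_v(b_i)=v_i$ for all $i\geq1$, that is, if
\begin{equation}\label{eNull}
(\sigma_i\alpha^{d_i}-1)v_i+2(Mv)_i=0\qquad(1\leq i\leq r).
\end{equation}
Using $\rho^*$ in place of $\rho$ gives $\psi_v^*$, $M^*$ and the notion of a \emph{$*$-null} vector.

\begin{proposition}\label{pNull}
If $D$ is exceptional, then for every frame there is a space of null vectors of dimension $h+1$ containing $(\frac{1-\alpha}2,1,\dots,1)$. The analogous statement holds for $*$-null vectors.
\end{proposition}

\begin{proof}
The group $H^1(\Pi_D,K(\rho))$ contains the first \'etale cohomology of the smooth projective curve $Y^2=D(T)$. There $\Phi$ acts semisimply \cite{Weil}, with $\alpha^{-1}$ as an eigenvalue of multiplicity at least $h$. On coboundaries $\Phi$ acts trivially. So there is an $h$-dimensional space of cocycles $\psi$ on $\Pi_D$ with $\psi\circ\varphi=\alpha^{-1}\psi$, containing no non-zero coboundary. Setting $\psi(a_0)=0$ gives $\psi(b_\theta)=\psi(x_\theta)$ for all $\theta$, so we obtain null vectors. The displayed vector corresponds to the coboundary $(1-\rho)/2$. Finally, $\alpha^*$ is a zero of the same order as $\alpha$.
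\end{proof}

\section{Reciprocity}\label{sRec}
View $W$ as a word in $2r+2$ letters $a_i,y_i$. Its Fox derivatives with respect to the $y_i$, evaluated in $\Lambda_D:=\Z_2[[\cF_D]]$, are
\[
\beta_i=b_1\cdots b_{i-1}(1-b_i)\quad(i\geq1),\qquad\beta_0=a_0y_0^qa_0^{-1}y_0^{-1}-a_0(1+y_0+\dots+y_0^{q-1}).
\]
They lie in $J_D:=\ker(\kappa\colon\Lambda_D\to\Z_2)$. Define a matrix $U=U(D)$ over $R$ by $(Uw)_i=(\rho\psi_w^*)(\beta_i)$, where the function $g\mapsto\rho(g)\psi_w^*(g)$ is extended linearly. Its entries are affine functions of those of $M^*$, with coefficients in $R$ that depend only on $\sigma$ and the $d_i$. For $i\geq1$ one finds
\begin{equation}\label{eU}
(Uw)_i=\rho^*(y_i)w_i+2\psi_w^*(y_i)+2(-1)^{i-1}\psi_w^*(b_1\cdots b_{i-1}).
\end{equation}
For $g\in\cF_D$ we write $\tilde g:=g/\kappa(g)\in\Lambda_D$.

\begin{lemma}\label{lBasis}
Every $x\in J_D$ is uniquely of the form $\sum_i\beta_i\nabla_i(x)$ with $\nabla_i(x)\in\Lambda_D$. The matrix $U$ is invertible, and
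\begin{equation}\label{eNabla}
(\rho\psi_w^*)(x)=\sum_i(Uw)_i\,\rho(\nabla_ix).
\end{equation}
\end{lemma}

\begin{proof}
The automorphism $g\mapsto\tilde g$ of $\Lambda_D$ shows that the $\tilde a_j-1$ form a right basis of $J_D$. The ideal $\mathfrak r$ generated by $2,a_1-1,\dots,a_r-1$ lies in the Jacobson radical. For $i\geq1$ we have $\beta_i\equiv(1-a_i)y_i^{-1}\bmod J_D\mathfrak r$, while killing $a_1,\dots,a_r$ sends $\beta_0$ to $1-\tilde a_0$. So the matrix expressing the $\beta_i$ in our basis is triangular modulo $\mathfrak r$ with units on the diagonal, hence invertible.

Applying the representation $\left(\begin{smallmatrix}\kappa&\rho\psi_w^*\\0&\rho\end{smallmatrix}\right)$ to $x=\sum\beta_i\nabla_i(x)$ gives \eqref{eNabla}. Taking $x=\tilde a_j-1$ there recovers $w_j$ from $Uw$ as an $R$-linear combination.
\end{proof}

\begin{proposition}\label{pRec}
Let $D_1,D_2$ be polynomials with the same degrees $d_1,\dots,d_r$. Equip each with a frame, and suppose that their signs agree. Write $M_1,M_2,U_1,U_2$ for their matrices, and put $N:=M_1-M_2$ and $H:=U_2^\top N$.
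\begin{enumerate}
\item[(a)] We have $H^\top=(U_1^\top N)^*$, where $*$ is applied entrywise.
\item[(b)] If $v$ is null for $D_1$ and $w$ is $*$-null for $D_2$, then $w^\top Hv=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
The discrete free group on the letters $a_i,y_i$ maps to $\cF_{D_1}$ and to $\cF_{D_2}$, and the two pullbacks of $\rho$ agree. On this group, let $f$ be a $\rho^*$-cocycle and $g$ a $\rho$-cocycle, both vanishing at $W$. Choosing $\omega$ freely on the letters, we obtain a homomorphism
\[
\Theta=\begin{pmatrix}\kappa&\rho f&\omega\\0&\rho&g\\0&0&1\end{pmatrix}.
\]
Two choices of $\omega$ differ by a $\kappa$-cocycle. Every $\kappa$-cocycle vanishes at $W$, because $\kappa(a_0)=q^{-1}$, $\kappa(y_0)=1$, and $\kappa(a_i)=1$, $\kappa(y_i)=q^{-d_i}$ for $i\geq1$. So $\Omega(f,g):=\omega(W)$ is well defined and bilinear. Let $\omega'$ and $\Omega'$ be obtained by exchanging the roles of $\rho$ and $\rho^*$. Then $\omega+\omega'-fg$ is a $\kappa$-cocycle, whence $\Omega(f,g)=-\Omega'(g,f)$.

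If $f$ and $g$ come from the same group $\cF_{D_j}$, then we can define $\Theta$ on that group, and $\Omega(f,g)=0$ by \eqref{eW}. If $g$ vanishes on all $a_i$, take $\omega=0$ on the letters. Fox's formula for the cocycle $(\omega,g)$ then gives $\Omega(f,g)=\sum_i(\rho f)(\beta_i)g(y_i)$. Indicating the polynomial by a subscript, we conclude that
\[
\Omega(\psi_{2,w}^*,\psi_{1,v})=\Omega(\psi_{2,w}^*,\psi_{1,v}-\psi_{2,v})=w^\top Hv.
\]
In the same way $\Omega'(\psi_{1,v},\psi_{2,w}^*)=-v^\top(U_1^\top N)^*w$. This proves (a).

For (b), take $f=\psi_{2,w}^*$ and $g=\psi_{1,v}$, and put $\omega(a_i)=w_iv_i/2$ for $i\geq1$. This is the unique value making $\Theta(a_i)$ an involution. Then $\Theta(b_i)$ is an involution that agrees with $\Theta(a_i)$ outside the corner, so the two are equal. Hence $\Theta(y_0a_0y_0^{-q}a_0^{-1})=\Theta(W)$, which is the identity outside the corner.

The eigenvalues $q^{-1},\alpha,1$ of $\Theta(a_0)$ are distinct. So we may conjugate by a unipotent upper triangular matrix to make $\Theta(a_0)$ diagonal, without changing $\Theta(W)$. As $\alpha,\alpha^*\notin\{1,q^{-1}\}$, both entries just above the diagonal of $\Theta(y_0)$ must now vanish. Then $\Theta(a_0y_0^qa_0^{-1})=\Theta(y_0)$, and therefore $\Omega(f,g)=0$.
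\end{proof}

\section{Gridding}\label{sGrid}
\subsection{Prime divisors}
The \emph{grid} of a pattern $d_1\leq\dots\leq d_r$ with sum $n$ is the set of monic squarefree $D$ whose prime factors have these degrees. If $d$ occurs $m_d$ times, the grid has at most $q^n/\prod_dd^{m_d}m_d!$ elements. This is $q^n$ times the probability of the corresponding cycle type in $S_n$, where $2^r$ has mean $n+1$ (see \cite[Section 7.1]{KPS}). So $O(q^nn^{-2})$ polynomials have $r>5\log n$, and \emph{we assume from now on that $r\leq5\log n$}.

Put $\Delta:=(\log n)^4$. Let $B_0$ be the set of $i$ such that $d_i\geq\Delta$ and $m_{d_i}=1$. Define
\[
r_0:=r-|B_0|,\qquad n_t:=\#\{i\in B_0:d_i\geq2^t\Delta\},\qquad\ell:=\min_{t\in\Z,\ 0\leq t\leq\log_2n}(t+n_t).
\]
The number $\ell\leq|B_0|$ is essentially the number of digits that we will control.

\begin{lemma}\label{lAnat}
For $C\geq1$ and real numbers $z_d\in[0,1]$ we have
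\[
\sum_{\textup{grids }X}\frac{|X|}{q^n}\,C^{r_0}\prod_{i\in B_0}z_{d_i}\ll_C\frac{(\log n)^{O_C(1)}}n\exp\Big(\sum_{d\leq n}\frac{z_d}d\Big).
\]
\end{lemma}

\begin{proof}
Replace $|X|/q^n$ by $1/\prod d^{m_d}m_d!$, so that each term is a product over the degrees $d$. The largest degree is at least $n/r$, so its factor is at most $Cr/n$ for large $n$. Deleting all copies of the largest degree is a map on patterns with fibres of size at most $5\log n$. Summing freely over the remaining multiplicities gives the bound
\[
\frac{25C(\log n)^2}n\prod_{d<\Delta}e^{C/d}\prod_{\Delta\leq d\leq n}\Big(1+\frac{z_d}d+O_C(d^{-2})\Big).\qedhere
\]
\end{proof}

\subsection{The first digit}
We now fix a non-empty grid, and let $D$ be uniform in it and independent of the frame. The primes $\pi_i$ with $i\in B_0$ are then uniform of their degree, and independent of each other and of the remaining primes.

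Given $B\subseteq B_0$, let $Q$ be the diagonal matrix with $Q_{jj}=1$ for $j\in B$ and $Q_{jj}=2$ for the other $j\in\{0,\dots,r\}$. Put $\hat v:=Qv$. Let $\mathcal V(D)$ be the set of reductions modulo $2$ of those $\hat v\in\OO^{r+1}$ that satisfy \eqref{eNull} modulo $4$ for all $i\in B$, or that satisfy the analogous system for $\alpha^*$.

\begin{lemma}\label{lFirst}
\begin{enumerate}
\item[(a)] For every $A>0$ there is $C>0$ such that $|\mathcal V(D)|\leq\exp(C(r-|B|+\sqrt{\log n}))$ with probability at least $1-n^{-A}$.
\item[(b)] Let $\alpha\equiv1\bmod\varpi$ and $e\geq1$. Put $\eta_B:=1$ if $d_i$ is even for all $i\in B$, and $\eta_B:=0$ otherwise. The probability that $(M_{ij}\bmod\varpi)_{i\in B,\,j\notin B}$ has a right kernel of dimension at least $e$ is $O(2^{e(r+1-|B|)}2^{-(e-\eta_B)|B|})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Reveal first the primes outside $B$ and then those in $B$ in increasing order, each time together with the data of the revealed set. Modulo $2$, the entry $M_{ij}$ with $i,j\geq1$ depends only on the $\{\pi_i,\pi_j\}$-data.

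When $i\in B$ is revealed, consider the vector $(M_{ij}\bmod\varpi)_j$, indexed by the earlier $j\geq1$. It is a function of the longitude $y_i$ that factors through a group of order $2^{O(r)}$. Replacing $y_i$ by $y_ia_j$ adds $\alpha^{d_i}$ to its $j$th coordinate. An affine subspace of codimension $c$ has $2^c$ disjoint translates by sums of such shifts. By Lemma \ref{lCheb}, the vector therefore lies in a given affine subspace of codimension $c$ with conditional probability at most $2^{-c}(1+1/r)$.

(a) By symmetry it is enough to treat the system for $\alpha$. Fix $\hat v_j\bmod4$ for $j\notin B$. The difference $z$ of two solutions satisfies
\[
(\sigma_i\alpha^{d_i}-1)z_i+2\sum_{j\in B}M_{ij}z_j\equiv0\bmod4\qquad(i\in B).
\]
Let $B'$ consist of the $i\in B$ with $\alpha^{d_i}\equiv1\bmod2$. Divide the $i$th equation by $2$ if $i\in B'$, and by $\sigma_i\alpha^{d_i}-1$ otherwise. The latter equations become $z_i\equiv0$ modulo $\varpi$. So there are at most $|\OO/2|^c$ possibilities for $z\bmod2$, where $c$ is the corank modulo $\varpi$ of
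\[
(M_{ij})_{i,j\in B'}+\operatorname{diag}\big((\sigma_i\alpha^{d_i}-1)/2\big).
\]
At the cost of a factor $2^r$ we replace $\sigma$ here by a fixed vector. The corank of the leading square block increases by at most $1$ at each step. It increases from $j$ to $j+1$ only if the new row, restricted to the old columns, lies in the old row space, which has codimension $j$. Summing over the times of these increases gives $\PP(c\geq c_0)\ll4^r2^{-c_0(c_0-1)/2}$. Now take $c_0$ to be a large multiple of $\sqrt{\log n}$.

(b) The matrix has entries in $\FF_2$, and $M_{i0}\equiv d_i$. There are at most $2^{e(r+1-|B|)}$ candidates for an $e$-dimensional subspace of its kernel over $\FF_2$. If a candidate does not contain the $0$th basis vector, it imposes $e$ independent affine conditions on the entries $j\geq1$ of each row. If it does, it imposes $e-1$ such conditions and forces $\eta_B=1$.
\end{proof}

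\section{The reflection principle}\label{sRef}
Fix a non-empty set $B\subseteq B_0$. Put $p:=\max B$ and $D':=D/\pi_p$. We keep the same indices for $D'$, and write $\rho',\psi_v',U',\beta_i',\nabla_i'$ for the objects attached to it. From now on all vectors have $v_p=0$. Accordingly we delete column $p$ from $M$ and $U$, and a matrix without row $p$ is given a zero row there when needed. We rescale by
\[
\hat M:=Q^{-1}MQ^{-1},\qquad\hat U:=QUQ^{-1},\qquad\hat U':=QU'Q^{-1}.
\]
Let $\cE$ denote the matrices over $R$ whose $(j,j)$ entry lies in $2R$ for all $j\in B-\{p\}$. For $m\geq1$ we define the truncation
\[
Y_m(D):=(\sigma(D),\hat M(D))\in\cY_m:=\{\pm1\}^r\times\big(\tfrac14\mathrm{Mat}(R)/2^{m-1}\cE\big).
\]
We write the group $\cY_m$ additively. It has order $\exp(O(mr^2))$.

\begin{lemma}\label{lEven}
The matrices $\hat U,\hat U'$ have entries in $R$. We have $\hat U^\top\cE\subseteq\cE$ and $\hat U'^\top\cE=\cE$. If $X\in\cE$ has zero row $p$, then $\hat U^\top X-\hat U'^\top X\in2\cE$.
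\end{lemma}

\begin{proof}
By \eqref{eU}, the entries $U_{ij}$ and $U'_{ij}$ are even when $1\leq i\neq j$. The characters and cocycles of $D$ and $D'$ agree modulo $2$. Hence $U_{ij}\equiv U'_{ij}\bmod2$ for $i\neq p$, and \eqref{eU} improves this to a congruence modulo $4$ when also $1\leq i\neq j$.

It follows that $\hat U$ and $\hat U'$ are integral, and congruent modulo $2$ outside row $p$. In a column $j\in B$ their off-diagonal entries are even, and congruent modulo $4$ outside row $p$. Since $\det\hat U'$ is a unit by Lemma \ref{lBasis}, all the claims follow.
\end{proof}

Now fix $I\subseteq B$ with $p\in I$ and $|I|=m\geq6$. For $g\in\cF_D$, let $\partial_jg\in R[[t_l:l\in I]]$ be the image of $\partial g/\partial a_j$ under the map $a_l\mapsto1+t_l$ for $l\in I$ and $a_l\mapsto\rho(a_l)$ for $l\notin I$. Setting all $t_l=-2$ in $\sum_j(\partial_jg)v_j$ gives $\psi_v(g)$. Setting $t_p=0$ instead gives $\psi'_v(g)$. For $l\neq j$, the value of $\partial_jg$ at $t_l=0$ depends only on the image of $g$ in $\cF_{D/\pi_l}$. In particular, for $A\subseteq I$,
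\begin{equation}\label{eDiv}
g\text{ is trivial in }\cF_{D/\pi_l}\text{ for all }l\in A\quad\Longrightarrow\quad\prod_{l\in A-\{j\}}t_l\ \Big|\ \partial_jg.
\end{equation}

\begin{mydef}
A \emph{loop} on a non-empty set $A\subseteq I-\{p\}$ is an element $\gamma\in\Pi_{D'}$ with $\rho'(\gamma)=1$ that is trivial in $\Pi_{D'/\pi_l}$ for all $l\in A$. We lift it to $\Pi_S$, for any $S\supseteq D'$, by using the same word in the $x_\theta$. Its \emph{form} $\lambda_\gamma$ is the vector defined by
\[
\psi'_v(\gamma)=2^{|A|-1}\lambda_\gamma^\top\hat v.
\]
\end{mydef}

By \eqref{eDiv}, the entries of $\lambda_\gamma$ lie in $R$, and those indexed by $B-A$ are even. If $l\in I-A-\{p\}$, then \eqref{eComm} shows that $[\gamma,a_l]$ is a loop on $A\cup\{l\}$ with the same form. Put
\[
\lambda_1\odot\lambda_2:=\lambda_1^*\lambda_2^\top+\lambda_2^*\lambda_1^\top.
\]
For forms of loops on disjoint sets, both summands lie in $\cE$. For a square matrix $\Sigma\in\cE$, let $\tau(\Sigma)\in\cY_m$ be the class of $2^{m-2}(\hat U'^\top)^{-1}\Sigma$, with trivial signs. Let $\cT\subseteq\cY_m$ be the subgroup generated by the $\tau(\lambda_1\odot\lambda_2)$, for all pairs of loops on disjoint sets. It is determined by the $D'$-data. By Lemma \ref{lEven}, it is killed by $2$ and maps to $0$ in $\cY_{m-1}$.

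\begin{theorem}\label{tRef}
There is a function $G_{D'}\colon\cF_{D'}\to\cY_m$, determined by the $D'$-data, with the following properties.
\begin{enumerate}
\item[(a)] We have $Y_m(D)=G_{D'}(y_p)+\sum_{l\in I}F_l$, where $F_l$ is determined by the $D/\pi_l$-data.
\item[(b)] $G_{D'}$ factors through a finite quotient of order $\exp(O(mr^2))$.
\item[(c)] If $\gamma_1,\gamma_2$ are loops on complementary subsets of $I-\{p\}$, then for all $y\in\cF_{D'}$
\[
G_{D'}(y[\gamma_1,\gamma_2])=G_{D'}(y)+\tau(\lambda_{\gamma_1}\odot\lambda_{\gamma_2}).
\]
\end{enumerate}
\end{theorem}

\begin{proof}
Let $\delta\colon\cF_D\to\Lambda_{D'}$ be the image of $\partial/\partial a_p$. Applying $\delta$ to \eqref{eW} gives
\[
\sum_{i\neq p}\beta_i'\,\delta(y_i)=z-z'\tilde y_p,
\]
where $z,z'\in\cF_{D'}$ are the images of $b_1\cdots b_ra_r^{-1}\cdots a_{p+1}^{-1}$ and $b_1\cdots b_{p-1}$. These are determined by the $D'$-data and lie in $\ker\kappa$. For $y\in\cF_{D'}$ and $i\neq p$ put $\delta_i(y):=\nabla_i'(z-z'\tilde y)$. Then $\delta(y_i)=\delta_i(y_p)$ by Lemma \ref{lBasis}. Writing $\mathrm{aug}$ for the augmentation, define a matrix $G(y)$ by
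\[
(G(y)v)_i:=2\psi_v'(\delta_i(y))-2\,\mathrm{aug}(\delta_i(y))\,\psi_v'(y_i)\quad(i\neq p),\qquad(G(y)v)_p:=\psi_v'(y).
\]
We let $G_{D'}(y)$ be the class of $Q^{-1}G(y)Q^{-1}$, with trivial signs.

(a) Put $t_l=-2$ for $l\neq p$. Then the coefficient of $t_p$ in $\sum_j(\partial_jg)v_j$ is $\mathrm{aug}(\delta g)\psi_v'(g)-\psi_v'(\delta g)$. Indeed, both expressions vanish on the generators and satisfy
\[
f(gg')=f(g)+\rho'(g)f(g')+\mathrm{aug}(\delta g)\rho'(g)\psi'_v(g').
\]
So $G(y_p)_{ij}$ is the contribution to $M_{ij}=(\partial_jy_i)(-2,\dots,-2)$ of the monomials that have degree $1$ in $t_p$ if $i\neq p$, and degree $0$ in $t_p$ if $i=p$.

Consider any other monomial. If it omits $t_l$ for some $l\in I-\{i,j\}$, then its coefficient is determined by the $D/\pi_l$-data, and we include its contribution in $F_l$. Otherwise it is divisible by $t_p\prod_{l\in I-\{i,j\}}t_l$, and it contributes a multiple of $2^{m+1-|\{i,j\}\cap B|}$. Such contributions lie in $2^{m-1}\cE$ after rescaling.

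Finally, $\sigma_i$ is the product over $j\geq1$ of $-1$ raised to the exponent sum of $a_j$ in $y_i$. Each factor is determined by the $\{\pi_i,\pi_j\}$-data, so it can be included in some $F_l$.

(b) Let $\mathfrak a\subseteq\Lambda_{D'}$ be the common kernel modulo $2^{m+1}$ of the representations $\mathrm{Aff}_v:=\left(\begin{smallmatrix}\rho'&\psi_v'\\0&1\end{smallmatrix}\right)$, for $v$ with entries in $R$. It has index $\exp(O(mr))$. The value $G_{D'}(y)$ depends only on $y\bmod\mathfrak a$ and $\tilde y\bmod J_{D'}\mathfrak a$. Both are multiplicative in $y$. Moreover, $\tilde y\in1+J_{D'}$ and $J_{D'}/J_{D'}\mathfrak a\cong(\Lambda_{D'}/\mathfrak a)^r$.

(c) Let $c_1,c_2$ be the conjugates of $\gamma_1,\gamma_2$ by $z'y$. Replacing $y$ by $y[\gamma_1,\gamma_2]$ leaves row $p$ unchanged, by \eqref{eComm}. It subtracts $\nabla_i'([c_1,c_2]-1)\,z'\tilde y$ from $\delta_i(y)$. By right linearity,
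\[
\nabla_i'([c_1,c_2]-1)=\big(\nabla_i'(c_1-1)\cdot(c_2-1)-\nabla_i'(c_2-1)\cdot(c_1-1)\big)c_1^{-1}c_2^{-1}.
\]
The matrices $\mathrm{Aff}_v(c_1-1)$ and $\mathrm{Aff}_v(c_2-1)$ are strictly upper triangular. So the change $X$ in $G(y)$ satisfies
\[
(Xv)_i=-2\kappa(y)^{-1}\big(\rho'(\nabla_i'(c_1-1))\,\psi_v'(c_2)-\rho'(\nabla_i'(c_2-1))\,\psi_v'(c_1)\big).
\]
On $\ker\rho'$, conjugation by $z'y$ multiplies $\psi'_v$ by $\rho'(z'y)$ and $\psi'^*_w$ by $\rho'^*(z'y)$. The product of these factors is $\kappa(y)$. Hence \eqref{eNabla} yields
\[
(U'w)^\top Xv=-2\big(\psi_w'^*(\gamma_1)\psi_v'(\gamma_2)-\psi_w'^*(\gamma_2)\psi_v'(\gamma_1)\big)=-2^{m-2}\,\hat w^\top\big(\lambda_{\gamma_1}^*\lambda_{\gamma_2}^\top-\lambda_{\gamma_2}^*\lambda_{\gamma_1}^\top\big)\hat v.
\]
The signs are irrelevant modulo $2^{m-1}\cE$, so Lemma \ref{lEven} completes the proof.
\end{proof}

\section{Repeated Cauchy--Schwarz}\label{sCS}
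\subsection{Invariance under translation}
We keep the notation of Section \ref{sRef}. In the next proposition the primes are treated in increasing order. This is why the $t$th prime only needs degree about $2^t\Delta$, however large $m$ is.

\begin{proposition}\label{pInv}
Suppose that the $t$th smallest element $l_t$ of $I$ satisfies $d_{l_t}\gg2^t\Delta$ for $1\leq t\leq m$. Then there is a constant $c_1>0$ such that for every $\cZ\subseteq\cY_m$
\[
\PP(Y_m(D)\in\cZ)=\EE\,\frac{|\cZ\cap(Y_m(D)+\cT)|}{|\cT|}+O(\exp(-c_1\Delta)).
\]
\end{proposition}

\begin{proof}
Expand $\mathbf 1_{\cZ}$ in characters $\xi$ of $\cY_m$. Since $\log|\cY_m|\ll(\log n)^3=o(\Delta)$, it suffices to prove a bound of the stated shape for
\[
A_0:=\EE\big[\xi(Y_m(D))\,\mathbf 1_{\xi|_\cT\neq1}\big].
\]
By Theorem \ref{tRef}(a), the integrand is $f\prod_{t<m}f_t$, where $f_t:=\xi(F_{l_t})$ and $f:=\xi(G_{D'}(y_p)+F_p)\mathbf 1_{\xi|_\cT\neq1}$.

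For each $t<m$ take an independent second copy of $\pi_{l_t}$. For $\mathbf a\in\{0,1\}^t$, let $D_{\mathbf a}$ be obtained from $D$ by using the second copy of $\pi_{l_u}$ whenever the $u$th coordinate of $\mathbf a$ is $1$. Let $\iota_t$ be the indicator that the two copies differ for each $u\leq t$. With $\mathcal C$ denoting complex conjugation, put
\[
A_t:=\EE\Big[\iota_t\prod_{\mathbf a\in\{0,1\}^t}\mathcal C^{|\mathbf a|}\Big(f\prod_{t<u<m}f_u\Big)(D_{\mathbf a})\Big].
\]
The function $f_t$ does not depend on $\pi_{l_t}$, and there are at least $q^{d_{l_t}/2}$ primes of degree $d_{l_t}$. So Cauchy--Schwarz, with $\pi_{l_t}$ as the inner variable, gives $|A_{t-1}|^2\leq|A_t|+q^{-d_{l_t}/2}$. Therefore
\[
|A_0|\leq\sum_{t<m}q^{-d_{l_t}/2^{t+1}}+|A_{m-1}|^{1/2^{m-1}}.
\]
The sum is acceptable by hypothesis.

To estimate $A_{m-1}$, condition on the $S$-data, where $S$ consists of all the primes involved except $\pi_p$. The integrand becomes a bounded constant times $P(y_p)$, where
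\[
P(y):=\prod_{\mathbf a\in\{0,1\}^{m-1}}\mathcal C^{|\mathbf a|}\xi(G_{D'_{\mathbf a}}(y)),\qquad y\in\cF_S.
\]
Suppose that the constant is non-zero. Then $\iota_{m-1}=1$, and there are loops $\gamma_1,\gamma_2$ for $D'$ on disjoint sets with $\xi(\tau(\lambda_{\gamma_1}\odot\lambda_{\gamma_2}))=-1$. After taking commutators with suitable $a_l$, we may assume that these sets are complementary in $I-\{p\}$.

The element $c:=[\gamma_1,\gamma_2]\in\Pi_S$ is trivial in $\Pi_{D'_{\mathbf a}}$ for every $\mathbf a\neq\mathbf 0$. Thus $P(yc)=-P(y)$ by Theorem \ref{tRef}(c). Now Lemma \ref{lCheb} and Theorem \ref{tRef}(b) give
\[
A_{m-1}\ll\exp(O(2^mmr^2))\,nq^{-d_p/2}.
\]
This suffices because $d_p\gg2^m\Delta$.
\end{proof}

\subsection{Types}
Let $h':=h$ in the central case and $h':=2$ otherwise. Let $C_0$ be a sufficiently large constant integer.

\begin{mydef}
A \emph{type} is a pair $(B,V)$. Here $B\subseteq B_0$ is non-empty with $|B_0-B|\leq C_0$, and $V$ is a matrix over $\OO/2$ with rows $V_0,\dots,V_r$ and $h'$ columns, such that
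\begin{itemize}
\item $V_p=0$ for $p=\max B$, and each row $V_i$ with $i\in B$ occurs for at least four indices in $B$;
\item modulo $\varpi$ the columns are independent in the central case, and non-zero otherwise.
\end{itemize}
A polynomial with a frame \emph{has type} $(B,V)$ if each column of $V$ is the reduction of an integral vector $\hat v$ such that $v$ is null and $v_p=0$. In the non-central case the second column should instead come from a $*$-null vector. Let $\cZ_m(B,V)\subseteq\cY_m$ be the set of all $Y_m(D_1)$, where $D_1$ runs over the polynomials in the grid, with any frame, that have type $(B,V)$. This set is not random.

In the central case, the \emph{defect} $e$ of the type is the rank modulo $\varpi$ of the rows $V_j$ with $j\notin B$. In the non-central case, $e:=1$ if this rank is positive and $\alpha\equiv\alpha^*\bmod2\OO$, and $e:=0$ otherwise.
\end{mydef}

\begin{lemma}\label{lType}
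If $|B_0|>C_0$, then every exceptional $D$, with any frame, has a type.
\end{lemma}

\begin{proof}
Take the spaces from Proposition \ref{pNull}. Call $i,j\in B_0$ equivalent if $v_i\equiv v_j\bmod4$ for all integral vectors $v$ in these spaces. There are $O(1)$ classes. Let $B$ be the union of those with at least four elements.

The condition $v_p=0$ cuts out a subspace of dimension $h$ in each space. For the columns of $V$ we use a basis of the lattice of vectors in this subspace with $\hat v$ integral. Such a basis is independent modulo $\varpi$. For these vectors $2v$ is integral, so equivalent indices in $B$ have equal rows.
\end{proof}

\begin{proposition}\label{pObs}
Let $(B,V)$ be a type of defect $e$. Let $I_0\subseteq B-\{p\}$ contain exactly three indices for each row of $V$ that occurs in $B$, and suppose that $I\supseteq I_0$. Then for every $D$ in the grid and every frame
\[
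|\cZ_m(B,V)\cap(Y_m(D)+\cT)|\leq2^{e-\nu}|\cT|.
\]
\end{proposition}

\begin{proof}
We may assume that the intersection is non-empty. Call $\Sigma$ a \emph{move} if it is a sum of matrices $\lambda_1\odot\lambda_2$, each formed from loops on disjoint sets. Call a move \emph{forbidden} if $\tau(\Sigma)$ is not a difference of two elements of the intersection. It suffices to find $\nu-e$ moves all of whose non-empty subsums are forbidden, since the intersection then has $2^{\nu-e}$ disjoint translates in the coset.

\medskip\noindent\emph{Step 1: a criterion.}
Suppose that $D_1,D_2$ have type $(B,V)$, that their truncations lie in $Y_m(D)+\cT$, and that $Y_m(D_1)-Y_m(D_2)=\tau(\Sigma)$. Then $D,D_1,D_2$ have the same signs, and their matrices $M$ agree modulo $2^{m-2}$. Hence so do their matrices $U$. Take $H$ from Proposition \ref{pRec} and delete row and column $p$. Lemma \ref{lEven} gives
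\[
Q^{-1}HQ^{-1}=2^{m-2}(\Sigma+2H_1)\qquad\text{with }H_1\in\cE.
\]
By Proposition \ref{pRec}(a), $H^\top\equiv H^*\bmod2^{2m-4}$. As $m\geq6$ and $\Sigma^\top=\Sigma^*$, we get $H_1^\top\equiv H_1^*\bmod2$. By Proposition \ref{pRec}(b),
\begin{equation}\label{eCrit}
\hat w^\top\Sigma\hat v+2\hat w^\top H_1\hat v=0
\end{equation}
whenever $v$ is null for $D_1$ and $w$ is $*$-null for $D_2$. Below, $\hat v$ and $\hat w$ always denote such vectors lifting columns of $V$. We show that $\Sigma$ is forbidden by contradicting \eqref{eCrit}. In particular, this works as soon as $\hat w^\top\Sigma\hat v\not\equiv0\bmod2$.

\medskip\noindent\emph{Step 2: basic loops.}
Let $b\in I_0$ satisfy $V_b=0$; there are three such indices. For $j\in I_0-\{b\}$, the commutator $[a_j,a_b]$ is a loop on $\{j,b\}$ with form $\hat v_j-\hat v_b$. For $1\leq j\notin B$ it is a loop on $\{b\}$ with form $\hat v_j-2\hat v_b$.

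For $j=0$, let $\theta^q$ be the marked root of $\pi_b$. Then $x_\theta\varphi(x_\theta)^{-1}$ is a loop on $\{b\}$. As $\theta$ is unmarked, it equals $[a_0,g_\theta a_b^qg_\theta^{-1}]$ in $\cF_{D'}$. So its form is $\hat v_0+(\alpha-1)(v_b+2\psi_v'(g_\theta))$. The coefficient of $v_0$ in $\psi_v'(g_\theta)$ is even, because $g_\theta$ lies in the normal closure of the $a_i$ with $i\geq1$.

Denote these forms by $\lambda_{j,b}$. On the columns of $V$ we have
\begin{equation}\label{eForms}
\lambda_{j,b}^\top\hat v\equiv\hat v_j\quad(j\geq1),\qquad\lambda_{0,b}^\top\hat v\equiv\hat v_0+(\alpha-1)\sum_{i\geq1}\mu_i\hat v_i\pmod2
\end{equation}
for certain $\mu_i\in R$. From now on $b\neq b'$ are two indices in $I_0$ with zero row.

\medskip\noindent\emph{Step 3: the central case.}
Choose indices $j_1,\dots,j_h$ whose rows are independent modulo $\varpi$, with $j_1,\dots,j_e\notin B$ and the others in $I_0$. After a change of basis of the columns, $V_{j_a}$ is the $a$th standard vector. For $a>e$, column $a$ then vanishes modulo $\varpi$ outside $B$.

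For $a<a'$ put $\Sigma_{aa'}:=\lambda_{j_a,b}\odot\lambda_{j_{a'},b'}$. For $a>e$, match the three indices of $I_0$ having row $V_{j_a}$ with the three having row $0$. This gives forms $\lambda_1,\lambda_2,\lambda_3$ of loops on disjoint sets, with entries in $\Z$. We put
\[
\Sigma_a:=\lambda_1\odot\lambda_2+\lambda_1\odot\lambda_3+\lambda_2\odot\lambda_3.
\]
We now have $\binom h2+h-e=\nu-e$ moves. Let $\Sigma$ be a non-empty subsum.

If some $\Sigma_{aa'}$ occurs in $\Sigma$, let $\hat w$ and $\hat v$ lift columns $a$ and $a'$. Since $\alpha\equiv1\bmod\varpi$, equation \eqref{eForms} gives $\hat w^\top\Sigma\hat v\equiv1\bmod\varpi$, so $\Sigma$ is forbidden.

Otherwise some $\Sigma_a$ occurs, and we let both $\hat w$ and $\hat v$ lift column $a$. In each summand of $\Sigma$ the three forms take the same value on $\hat v$ modulo $2$. This value is $1$ for $\Sigma_a$ and $0$ for the other summands. Hence $\Sigma\hat v\equiv0\bmod2$, and
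\[
\hat w^\top\Sigma\hat v\equiv\hat v^\top\Sigma\hat v\equiv6\bmod4.
\]
On the other hand $H_1$ is symmetric modulo $2$, so $\hat w^\top H_1\hat v\equiv\sum_j(H_1)_{jj}\hat v_j^2\bmod2$. This vanishes modulo $\varpi$, since $(H_1)_{jj}$ is even for $j\in B$ and $\varpi\mid\hat v_j$ for $j\notin B$. So the left side of \eqref{eCrit} is $2$ modulo $2\varpi$, and $\Sigma$ is forbidden.

\medskip\noindent\emph{Step 4: the non-central case.}
We may assume that $e=0$, and we need one forbidden move. Now $\hat v$ lifts the first column and $\hat w$ the second.

Suppose first that $\alpha\equiv\alpha^*\bmod2\OO$. Then $*$ is trivial modulo $2\OO$, and both columns vanish modulo $\varpi$ outside $B$. After scaling we have $\hat v_j\equiv1\bmod2$ for some $j\in I_0$. Put $z:=\hat w-\hat w_j\hat v$. If $z\equiv0\bmod2$, we can scale so that $\hat w\equiv\hat v$, and the move $\Sigma_a$ of Step 3, built from the row $V_j$, is forbidden by the same argument. Otherwise choose $j'$ with $z_{j'}\not\equiv0\bmod2$, taking $j'\geq1$ if possible and $j'\in I_0$ if $j'\in B$. By \eqref{eForms}, the move $\Sigma=\lambda_{j,b}\odot\lambda_{j',b'}$ satisfies $\hat w^\top\Sigma\hat v\equiv z_{j'}\not\equiv0\bmod2$.

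Suppose next that $\alpha\not\equiv\alpha^*\bmod2\OO$. By \eqref{eForms} there are basic loops $\gamma_1,\gamma_2$ on disjoint sets such that $\lambda_{\gamma_1}^\top\hat v$ and $\hat w^\top\lambda_{\gamma_2}^*$ are units. Here we use the index $0$ only if no other coordinate is a unit. Let $\gamma_1$ be a loop on $A$, so $|A|\leq2$. Then $\varphi(\gamma_1)$ is also a loop on $A$.

Since $Y_{m-1}(D)\in\cZ_{m-1}(B,V)$, the vector $v$ satisfies \eqref{eNull} for $D$ modulo $4$. Hence $\psi_v(b_\theta)\equiv\psi_v(x_\theta)\bmod4$ for all $\theta\in Z_D$, and so $\psi_v(\varphi(\gamma_1))\equiv\alpha^{-1}\psi_v(\gamma_1)\bmod4$. By \eqref{eDiv}, the cocycles $\psi_v$ and $\psi_v'$ agree modulo $2^{|A|}$ on $\gamma_1$ and on $\varphi(\gamma_1)$. The same applies to $w$, so
\[
\lambda_{\varphi(\gamma_1)}^\top\hat v\equiv\alpha^{-1}\lambda_{\gamma_1}^\top\hat v,\qquad\hat w^\top\lambda_{\varphi(\gamma_1)}^*\equiv(\alpha^*)^{-1}\hat w^\top\lambda_{\gamma_1}^*\pmod2.
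\]
For the moves $\lambda_{\gamma_1}\odot\lambda_{\gamma_2}$ and $\lambda_{\varphi(\gamma_1)}\odot\lambda_{\gamma_2}$, the values of $\hat w^\top\Sigma\hat v$ modulo $2$ are therefore $x+u$ and $(\alpha^*)^{-1}x+\alpha^{-1}u$, for some $x\in\OO$ and some unit $u$. They cannot both vanish, so one of the two moves is forbidden.
\end{proof}

\subsection{Proof of the main theorems}
For a grid, put $\eta:=1$ if $d_i$ is odd for at most $C_0$ indices $i\in B_0$, and $\eta:=0$ otherwise.

\begin{theorem}\label{tGrid}
The proportion of exceptional polynomials in a grid with $r\leq5\log n$ is at most
\[
\exp\big(O(r_0+\sqrt{\log n})\big)\,2^{-(\nu-\eta)\ell}+O(n^{-1}).
\]
\end{theorem}

\begin{proof}[Proof that Theorem \ref{tGrid} implies Theorems \ref{tMain} and \ref{tLine}]
We bound $2^{-(\nu-\eta)\ell}$ by the sum of $2^{-(\nu-\eta)(t+n_t)}$ over $0\leq t\leq\log_2n$. For each $t$ we sum over the grids using Lemma \ref{lAnat}.

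For the grids with $\eta=0$, take $z_d=1$ for $d<2^t\Delta$ and $z_d=2^{-\nu}$ otherwise. They contribute
\[
\ll q^nn^{-1+\epsilon}\cdot2^{-\nu t}\cdot2^t(n/2^t)^{2^{-\nu}}.
\]
For the grids with $\eta=1$, we may take $z_d=1/\log n$ for odd $d$, at the cost of a factor $(\log n)^{C_0}$. For even $d$ we take $z_d=1$ if $d<2^t\Delta$ and $z_d=2^{1-\nu}$ otherwise. These grids contribute
\[
\ll q^nn^{-1+\epsilon}\cdot2^{-(\nu-1)t}\cdot2^{t/2}(n/2^t)^{2^{-\nu}}.
\]
For all $\nu\geq1$ both expressions are at most $q^nn^{-1+2^{-\nu}+\epsilon}$, as required.
\end{proof}

\begin{proof}[Proof of Theorem \ref{tGrid}]
Let $m_0\geq6$ be a constant integer that bounds $|I_0|$ for all types, and put $m_1:=\ell-C_0$. We may assume that $m_1>m_0$, as the bound is trivial otherwise. By Lemma \ref{lType}, the proportion in question is at most $\sum_{(B,V)}P_{m_1}(B,V)$, where
\[
P_m(B,V):=\PP\big(Y_m(D)\in\cZ_m(B,V)\big).
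\]

Fix a type of defect $e$, and let $m_0<m\leq m_1$. Let $I$ consist of $I_0$ and the $m-|I_0|$ largest elements of $B-I_0$. Since $n_t\geq\ell-t$, the $j$th largest element of $B$ has degree at least $2^{m_1-j}\Delta$ for $j\leq m_1$. So the $t$th smallest element of $I$ has degree at least $2^{t-1}\Delta$ if $t>|I_0|$, and at least $\Delta$ in any case. Thus Proposition \ref{pInv} applies.

The coset $Y_m(D)+\cT$ meets $\cZ_m(B,V)$ only if $Y_{m-1}(D)\in\cZ_{m-1}(B,V)$. Hence Propositions \ref{pInv} and \ref{pObs} give $P_m\leq2^{e-\nu}P_{m-1}+O(\exp(-c_1\Delta))$. By iteration,
\begin{equation}\label{eIter}
P_{m_1}(B,V)\ll2^{-(\nu-e)\ell}P_{m_0}(B,V)+r\exp(-c_1\Delta).
\end{equation}
There are only $n^{O(1)}$ types, so the last term is negligible.

Now fix $B$ and $e$. If $Y_{m_0}(D)\in\cZ_{m_0}(B,V)$, then the columns of $V$ lie in $\mathcal V(D)$. If moreover $e\geq1$, then $\alpha\equiv\alpha^*\equiv1\bmod\varpi$, and for $i\in B$ equation \eqref{eNull} reduces to $\sum_{j\notin B}M_{ij}\hat v_j\equiv0\bmod\varpi$. So the event in Lemma \ref{lFirst}(b) occurs.

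We have $|B|\geq\ell-C_0$, $r-|B|\leq r_0+C_0$ and $\eta_B\leq\eta$. Lemma \ref{lFirst}, with $A$ large, therefore gives
\[
\sum_{V\text{ of defect }e}P_{m_0}(B,V)\leq\exp\big(O(r_0+\sqrt{\log n})\big)\,2^{-(e-\eta)\ell}+n^{-2},
\]
where part (b) is not needed if $e=0$. Inserting this into \eqref{eIter} and summing over the $O(r^{C_0})$ choices of $B$ and $e$ proves the theorem.
\end{proof}

\end{document}
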